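\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{question}[lemma]{Question}
\numberwithin{lemma}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\W}{\mathfrak{W}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\abs}{\mathrm{abs}}
\newcommand{\rel}{\mathrm{rel}}
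\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}

\title{Gradient Flows and Analytic Torsion on Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper proves the Cheeger--M\"uller theorem, in the general form due to Bismut and Zhang, for every compact proper \'etale differentiable stack. The theorem computes the Ray--Singer metric of an arbitrary flat vector bundle from an arbitrary Morse function, with an explicit correction coming from the isotropy groups. The orbifold need not be covered by a manifold, and the gradient flow need not be Morse--Smale. In particular, the analytic torsion of a unitary flat bundle on an oriented orbifold of odd dimension is equal to its Reidemeister torsion.
\end{abstract}

\section{Introduction}

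This paper carries the Cheeger--M\"uller theorem from manifolds to orbifolds. Its starting point is Hepworth's construction of flows on proper differentiable stacks \cite{Flows}, whose purpose was to make the invariants of a stack computable from the gradient flow of a Morse function. The Morse inequalities are known for orbifolds \cite{Ineq} and for more general stacks \cite{OV}, and Morse complexes have been constructed when the flow is Morse--Smale \cite{CH,OV}. On a manifold, Morse Theory goes much further and computes a combination of the determinants of the Laplacians. This was conjectured by Ray and Singer \cite{RaySinger}, proved by Cheeger \cite{Cheeger} and M\"uller \cite{Muller78,Muller93}, and extended to all flat bundles by Bismut and Zhang \cite{BZ}. Ma defined the analytic side for orbifolds \cite{Ma}; see also \cite{SY}. To our knowledge the comparison with Morse Theory has remained open.

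There are two difficulties. An orbifold need not be a finite quotient of a manifold, so the equivariant theorems of Lott--Rothenberg \cite{LR}, L\"uck \cite{Luck} and Bismut--Zhang \cite{BZeq} do not apply to it. Moreover, a flow line that lies in the singular locus can be forced to be non-transverse, so a given Morse function may have no Morse--Smale gradient at all.

Let $\X$ be a closed orbifold with a Riemannian metric $g$, and let $F$ be a flat complex vector bundle on $\X$ with a Hermitian metric $h$, not necessarily flat. The two objects that we compare are metrics on the line
\[\lambda(\X)=\bigotimes_q\bigl(\det H^q(\X;F)\bigr)^{(-1)^q}.\]

\begin{definition*}
The \emph{Ray--Singer metric} $\|\cdot\|_\RS$ is the metric given by the $L^2$-norm of harmonic forms, multiplied by $\prod_q(\det'\Delta_q)^{(-1)^qq/2}$. Here $\det'\Delta_q$ is the zeta-regularized product of the nonzero eigenvalues of the Laplacian on $q$-forms.
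\end{definition*}

Now let $f$ be a Morse function on $\X$. A critical point $p$ has a finite isotropy group $G_p$, and the Hessian splits its tangent space into representations $V_p^-\oplus V_p^+$. Write $\ind p=\dim V_p^-$ and let $o_p$ be the orientation line of $V_p^-$. Filtering $\X$ by the sublevel sets of $f$ gives an isomorphism
\[\lambda(\X)\cong\bigotimes_p\bigl(\det\,(F_p\otimes o_p)^{G_p}\bigr)^{(-1)^{\ind p}}.\]

\begin{definition*}
The \emph{Milnor metric} $\|\cdot\|_f$ is the metric obtained from this isomorphism by giving $(F_p\otimes o_p)^{G_p}$ the Hermitian form $h/|G_p|$.
\end{definition*}

When $\X$ is a manifold with a Morse--Smale gradient, this is the torsion of the Morse complex. The definition itself involves no transversality.

Our theorem has two further ingredients. For an orthogonal transformation $\gamma$ of $V$ put
\[J(\gamma,V)=\sum j(a),\qquad j(a)=2\Gamma'(1)-\frac{\Gamma'}{\Gamma}(a)-\frac{\Gamma'}{\Gamma}(1-a),\]
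where the sum runs over the eigenvalues $e^{2\pi ia}$ of $\gamma$ with $0<a<1$, counted with multiplicity. Next, the \emph{inertia stack} $\Lambda\X$, whose points are pairs $(x,\gamma)$ with $\gamma\in G_x$, carries the closed $1$-form $\theta=\tr(\gamma\,h^{-1}dh)$. Its tangent bundle carries the angular form $\psi$ of Chern and Mathai--Quillen, which is recalled in \S\ref{DefectDefinitions}.

\begin{theorem*}
Let $\X$ be any closed orbifold, $F$ any flat bundle, $f$ any Morse function and $\xi$ any gradient field of $f$. Then
\begin{multline*}
\log\frac{\|\cdot\|^2_\RS}{\|\cdot\|^2_f}=-\int_{\Lambda\X}\theta\wedge\xi^*\psi\\
+\frac14\sum_p\frac1{|G_p|}\sum_{\gamma\in G_p}(-1)^{\dim(V_p^-)^\gamma}\tr(\gamma|F_p)\bigl(J(\gamma,V_p^+)-J(\gamma,V_p^-)\bigr).
\end{multline*}
\end{theorem*}

If $\X$ is a manifold then the second line disappears and we have the formula of \cite{BZ}. If $\X=[M/G]$ with $G$ finite and $\xi$ is Morse--Smale, then we have the formula of \cite{BZeq}, where the function $j$ already appears. Neither result is used in the proof. Comparison theorems are also known for isolated conical singularities \cite{Ludwig} and for wedge singularities \cite{ARS}, but their hypotheses exclude the general orbifold.

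Call $f$ \emph{stable} if every $G_p$ acts trivially on $V_p^-$. Such functions always exist, and they build $\X$, up to homotopy, from cells $D^k\times BG_p$. For them the theorem has the following consequences.
\begin{itemize}
\item If $h$ is flat then $\|\cdot\|_f$ does not depend on the stable function $f$. We call it the \emph{Reidemeister metric}.
\item If in addition $\X$ is oriented and of odd dimension, then the Ray--Singer and Reidemeister metrics are equal. This is the conjecture of Ray and Singer for orbifolds.
\item For an effective oriented rational homology sphere of odd dimension, the volume and the determinants $\det'\Delta_q$ are tied by an exact formula to the torsion in the cohomology of the underlying space and the orders of the isotropy groups.
\end{itemize}
All of our results concern \'etale stacks. We prove nothing about isotropy groups of positive dimension.

The proof cuts $\X$ into pieces, as did those of Cheeger, L\"uck and Vishik \cite{Vishik}. The boundary conditions in our gluing theorem are Vishik's, and their conjugation to a fixed domain follows Lesch \cite{Lesch}; see also \cite{BM}. The use of products to determine local constants is in the spirit of Braverman \cite{Braverman}, and the use of filtrations to define a Milnor metric is that of \cite{Milnor,SYflow}. What makes these methods work here is that an orbifold with boundary, or even with corners, can be regarded as a closed orbifold with mirrors. We can therefore cut \emph{along} the flow lines as well as across them. This separates each critical point from the rest of $\X$, and what remains is a product.

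Here is the plan of the paper. In \S\ref{MetricsSection} we define the two metrics, allowing a boundary. In \S\ref{GluingSection} we prove a gluing theorem for the Ray--Singer metric. In \S\ref{ComparisonSection} we state the main theorem in full and reduce it to the calculation of one number for each critical point. That calculation takes place on global quotients and is made in \S\ref{QuotientsSection}. The consequences above are derived in \S\ref{StableSection}. Two appendices record the facts that we quote about heat kernels and about change of metric.

\setcounter{tocdepth}{1}
\tableofcontents

\section{Metrics on the Determinant Line}\label{MetricsSection}

This section sets up the objects of the introduction. Conventions are fixed in \S\ref{LinesSubsection}, the Ray--Singer metric is treated in \S\ref{RSSubsection}, and the Milnor metric in \S\ref{MilnorSubsection}.

\subsection{Flat bundles and determinant lines.}\label{LinesSubsection}

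An \emph{orbifold} is a proper \'etale differentiable stack. Locally it has the form $[U/G]$ with $G$ finite, and we do not require the action to be effective. To integrate over this chart we integrate over $U$ and divide by $|G|$. The corresponding chart of $\Lambda\X$ is $[\bigsqcup_\gamma U^\gamma/G]$. A boundary is always modelled on $[U\times[0,1)/G]$ with $G$ acting trivially on the interval, so the fixed set of a reflection does not count as boundary. \emph{Closed} means compact and without boundary.

A flat bundle $F$ is locally $[U\times F_0/G]$ for a complex representation $F_0$. Its flat sections form a sheaf $\F$ on the underlying space $\bar\X$, with stalks $F_x^{G_x}$, and the $F$-valued forms are a fine resolution of $\F$. For the locally closed subsets $S\subset\bar\X$ that we shall meet, put
\[\lambda(S)=\bigotimes_q\bigl(\det H^q_c(S;\F)\bigr)^{(-1)^q},\qquad\chi(S)=\sum_q(-1)^q\dim H^q_c(S;\F).\]
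If $S'\subset S$ is closed then the long exact sequence gives
\begin{equation}\label{Fusion}
\lambda(S)\cong\lambda(S')\otimes\lambda(S\setminus S').
\end{equation}
These isomorphisms are associative for chains $S''\subset S'\subset S$. They are compatible with the isomorphism $\det C\cong\det H^*(C)$ that exists for any finite-dimensional complex $C$. See \cite{KM,Milnor}. Signs play no role, since we only ever take norms.

\subsection{The Ray--Singer metric.}\label{RSSubsection}

Let $\X$ be closed, with metrics $g$ and $h$. We write $\Tr'$ for the trace on the orthogonal complement of the harmonic forms, and $\Str$ and $\Str'$ for alternating sums of traces over all degrees. Put
\[Z(t)=\sum_q(-1)^{q+1}q\Tr'e^{-t\Delta_q},\qquad\zeta(s)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}Z(t)\,dt.\]
By Proposition~\ref{HeatProposition}, $\zeta$ continues holomorphically to $s=0$. It is convenient to work with logarithms of squared norms, and so we write
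\[R(\X)=\log\|\cdot\|^2_\RS=\log|\cdot|^2_{L^2}+\zeta'(0).\]
For any $\mu>0$ we obtain the same metric if we take the $L^2$-metric on the determinant of the complex spanned by eigenforms with eigenvalue less than $\mu$, and retain only the remaining eigenvalues in $\zeta$.

\begin{definition}[Mirrors]
Let $\W$ be a compact orbifold with boundary, and suppose that $g$ and $h$ are products on a collar. Label each boundary component \emph{absolute} or \emph{relative}. The \emph{mirror} of $\W$ is the closed orbifold obtained by replacing each boundary chart $[U\times[0,1)/G]$ with $[U\times(-1,1)/G\times\Z_2]$. We extend $F$ by letting the reflection act as $+1$ along absolute components and as $-1$ along relative ones. Then $R(\W)$ denotes the Ray--Singer metric of the mirror.
\end{definition}

The mirror has the same underlying space as $\W$, and its sheaf of flat sections is $\F$ with the stalks on the relative boundary $\partial_\rel\W$ replaced by zero. So $R(\W)$ is a metric on $\lambda(\W\setminus\partial_\rel\W)$.

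\begin{lemma}\label{ElementaryLemma}\hfill
\begin{enumerate}
\item For products of closed orbifolds, bundles and metrics, the K\"unneth isomorphism identifies $R(\X\times\X')$ with $\chi(\X')R(\X)+\chi(\X)R(\X')$.
\item Take trivial coefficients and evaluate $R$ on the integral generator. An interval has $R=-\log2$ if at least one end is absolute. A circle has $R=0$.
\item If $h$ is flat then $\zeta=0$ on any closed oriented $2$-orbifold.
\end{enumerate}
\end{lemma}
\begin{proof}
The first part follows from $\Str e^{-t\Delta}=\chi$ and the additivity of degree under products. For the second, let $L$ be the length. If the ends have different labels, then the eigenvalues on $1$-forms are $(\pi(k-\frac12)/L)^2$ for $k\geq1$, with determinant $2$. If both ends are absolute they are $(\pi k/L)^2$, with determinant $2L$. On the circle they are $(2\pi k/L)^2$, each twice, with determinant $L^2$. The squared $L^2$-norms of the generators are $1$, $L$ and $L^2$ respectively. In the third part, $\Delta_0$ and $\Delta_2$ have the same spectrum, and the nonzero spectrum of $\Delta_1$ is the union of their nonzero spectra.
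\end{proof}

\subsection{The Milnor metric.}\label{MilnorSubsection}

A function on an orbifold is \emph{Morse} if it is Morse in every chart. Such functions exist, and around a critical point $p$ there is a chart in $V_p^-\oplus V_p^+$, with $G_p$ acting orthogonally, on which $f=f(p)-|x|^2+|y|^2$ \cite{Ineq}. A \emph{gradient field} of $f$ is its gradient with respect to some Riemannian metric, which need not be $g$.

A compactly supported vector field on a proper stack has a flow, unique up to a unique $2$-morphism \cite{Flows}. Consequently the flow of $\xi/(\xi f)$ identifies any region swept out by flow segments that avoid the critical points with the product of part of a level set and an interval. Parallel transport then identifies $F$ with a pullback. We use these identifications freely.

\begin{definition}
A \emph{cobordism} is a compact orbifold $\W$ with a Morse function $f\colon\W\to[a,b]$, such that $a$ and $b$ are regular values and the boundary consists of $\Y_-=f^{-1}(a)$ and $\Y_+=f^{-1}(b)$. Either of these may be empty. We fix collars of $\Y_\pm$ whose collar coordinate is $f$. We label $\Y_-$ relative and $\Y_+$ absolute.
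\end{definition}

\begin{lemma}\label{MorseLemma}
Let $a'<b'$ be regular values with at most one critical value between them. Then restriction to the negative discs gives isomorphisms
\[H^q_c\bigl(f^{-1}(a',b'];\F\bigr)\cong\bigoplus(F_p\otimes o_p)^{G_p},\]
where the sum is over the critical points of index $q$ in $f^{-1}(a',b']$.
\end{lemma}
\begin{proof}
Choose a gradient field. The points of $f^{-1}(a',b']$ that flow up to $p$ form a closed subset, which is the quotient by $G_p$ of an open disc in $V_p^-$. Its compactly supported cohomology is $(F_p\otimes o_p)^{G_p}$, in degree $\ind p$. All other points flow up to $f^{-1}(b')$. The fibres of the resulting map to $f^{-1}(b')$ are half-open intervals along which $\F$ is constant. These have no compactly supported cohomology, and so by the Leray spectral sequence neither does their union.
\end{proof}

The isomorphism can be computed on any small invariant disc of dimension $\ind p$ on which $f$ has a nondegenerate maximum at $p$. Any two such discs are isotopic, so the choice of gradient field is immaterial. Lemma~\ref{MorseLemma} and \eqref{Fusion} now define the Milnor metric on $\lambda(\W\setminus\Y_-)$ exactly as in the introduction. We write
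\[M(\W)=\log\|\cdot\|_f^2.\]

\section{Gluing}\label{GluingSection}

This section describes what happens to the Ray--Singer metric when an orbifold is cut along a hypersurface. The result is stated in \S\ref{GluingStatement}. In \S\ref{FamilySubsection} we join the cut and uncut orbifolds by a family of complexes, and in \S\ref{GluingProofs} we follow the metric along that family.

\subsection{The gluing theorem.}\label{GluingStatement}

Let $\X$ be a closed orbifold that is the union of two orbifolds $\A$ and $\B$ along their common boundary $\Y$. Suppose that $g$ and $h$ are products on a two-sided collar of $\Y$. The orbifold $\X$ is allowed to be a mirror, and $\Y$ may meet its reflection locus.

\begin{theorem}[Gluing]\label{GluingTheorem}
Label $\Y$ absolute in $\A$ and relative in $\B$. Then under the isomorphism $\lambda(\X)\cong\lambda(\A)\otimes\lambda(\B\setminus\Y)$ we have
\[R(\X)=R(\A)+R(\B)+\chi(\Y)\log2.\]
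\end{theorem}

\subsection{A family of complexes.}\label{FamilySubsection}

Let $r$ be the distance from $\Y$. To simplify notation we take the collars of $\Y$ in $\A$ and in $\B$ both to be $\Y\times[0,1)$. A pair $(a,b)$ of forms on $\A$ and $\B$ can then be regarded, near $\Y$, as a single form on $\Y\times[0,1)$ with values in $F\otimes\C^2$. We write $P_\A$ and $P_\B$ for the projections onto the two members of the pair.

For $0\leq\alpha\leq\pi/4$ let $\ell_\alpha\subset\C^2$ be the line through $(\cos\alpha,\sin\alpha)$. We define two complexes of pairs.
\begin{itemize}
\item $\E_\alpha^+$ consists of the pairs that are smooth up to the boundary and whose pullback to $\Y$ takes values in $F\otimes\ell_\alpha$.
\item $\E_\alpha\subset\E_\alpha^+$ consists of the pairs that extend smoothly to $\Y\times(-1,1)$ in such a way that the $\ell_\alpha$-component is invariant under $r\mapsto-r$ and the $\ell_\alpha^\perp$-component changes sign.
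\end{itemize}
Thus $\E_{\pi/4}$ is the de Rham complex of $\X$, while $\E_0$ is the de Rham complex of the disjoint union of the mirrors of $\A$ and $\B$. The inclusion $\E_\alpha\subset\E_\alpha^+$ is a quasi-isomorphism, because the Poincar\'e lemma, applied to each component, shows that both are fine resolutions of the same sheaf. Along $\Y$ the $dr$-part of an element of $\E_\alpha$ takes values in $F\otimes\ell_\alpha^\perp$. So Green's formula has no boundary term:
\begin{equation}\label{Green}
\langle d\omega,\omega'\rangle=\langle\omega,d^*\omega'\rangle\qquad(\omega\in\E_\alpha^+,\ \omega'\in\E_\alpha).
\end{equation}

Choose a function $\varphi(r)$ equal to $1$ near $r=0$ and to $0$ for $r\geq\frac12$. Let $I=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The unitary operator $U_\alpha=\exp(\alpha\varphi I)$ carries $\E_0$ onto $\E_\alpha$, and
\[U_\alpha^{-1}dU_\alpha=d+\alpha E,\qquad E=d\varphi\wedge I.\]
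The operator $E$ commutes with $U_\alpha$ and is bounded on every Sobolev space. So $d+d^*$ on $\E_\alpha$ is conjugate to a bounded perturbation, linear in $\alpha$, of the same operator on $\E_0$. It is therefore essentially self-adjoint and has discrete spectrum, and its eigenforms lie in $\E_\alpha$. Its eigenvalues depend continuously on $\alpha$ and move by a uniformly bounded amount. We write $\Delta_\alpha$ for its square. By \eqref{Green}, the orthogonal projection onto any finite sum of eigenspaces of $\Delta_\alpha$ is a chain map on $\E_\alpha^+$. If the harmonic forms are included then it is a quasi-isomorphism.

\begin{lemma}\label{TraceLemma}
As $t\to0$ the following hold up to an error $O(t^\infty)$, uniformly in $\alpha$.
\begin{enumerate}
\item In each degree, $\Tr e^{-t\Delta_\alpha}=\Tr e^{-t\Delta_0}$.
\item $\Str(P_\B e^{-t\Delta_\alpha})=\chi(\B\setminus\Y)+\chi(\Y)\sin^2\alpha$.
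\end{enumerate}
\end{lemma}
\begin{proof}
Fix a degree. Write $B_\abs(t)$ and $B_\rel(t)$ for the heat traces of $\B$ with its two labellings, and define $A_\abs$ and $A_\rel$ likewise. On the collar, $\Delta_\alpha$ is the sum of the absolute Laplacian on the $\ell_\alpha$-component and the relative Laplacian on the $\ell_\alpha^\perp$-component. Away from $\Y$ all of these operators agree. Apply Lemma~\ref{LocalityLemma} to the region $r\leq\frac12$ and to its complement. Up to $O(t^\infty)$ we find
\begin{align*}
\Tr(P_\A e^{-t\Delta_\alpha})&=\cos^2\alpha\,A_\abs+\sin^2\alpha\,A_\rel,\\
\Tr(P_\B e^{-t\Delta_\alpha})&=\sin^2\alpha\,B_\abs+\cos^2\alpha\,B_\rel,\\
A_\abs-A_\rel&=B_\abs-B_\rel,
\end{align*}
the last because both sides are determined by the collar. Adding the first two lines and using the third gives part 1. The alternating sums of $B_\abs$ and $B_\rel$ over all degrees are $\chi(\B)=\chi(\B\setminus\Y)+\chi(\Y)$ and $\chi(\B\setminus\Y)$, which gives part 2.
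\end{proof}

Part 1 shows that $\E_\alpha$ has a Ray--Singer metric $R_\alpha$, defined as in \S\ref{RSSubsection}. We write $Z_\alpha$ and $\zeta_\alpha$ for the associated functions. There is a short exact sequence
\begin{equation}\label{Sequence}
0\to\Omega(\B,\Y)\to\E_\alpha^+\to\Omega(\A)\to0,
\end{equation}
where $\Omega(\A)$ denotes the forms smooth up to the boundary, and $\Omega(\B,\Y)$ denotes those on $\B$ whose pullback to $\Y$ vanishes. It gives an isomorphism $\tau_\alpha$ from $\lambda(\A)\otimes\lambda(\B\setminus\Y)$ to $\det H^*(\E_\alpha)$. Fix a nonzero element $\sigma$ of the first line and set
\[N(\alpha)=R_\alpha(\tau_\alpha\sigma).\]
Theorem~\ref{GluingTheorem} asserts that $N(\pi/4)-N(0)=\chi(\Y)\log2$. Since $\int_0^{\pi/4}2\tan\alpha\,d\alpha=\log2$, it follows from the next two lemmas.

\begin{lemma}\label{VariationLemma}
For $\alpha>0$ we have $N'(\alpha)=2\chi(\Y)\tan\alpha$.
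\end{lemma}

\begin{lemma}\label{ContinuityLemma}
The function $N$ is continuous at $\alpha=0$.
\end{lemma}

\subsection{Proofs.}\label{GluingProofs}

\begin{proof}[Proof of Lemma~\ref{VariationLemma}]
For $\alpha>0$ the map $S_\alpha=P_\A+\tan\alpha\,P_\B$ is an isomorphism of complexes $\E^+_{\pi/4}\to\E^+_\alpha$. So the harmonic forms have constant dimension, the projection $\Pi_\alpha$ onto them is smooth in $\alpha$, and the nonzero eigenvalues are locally uniformly bounded away from zero. Put $\kappa=1/(\sin\alpha\cos\alpha)$, the derivative of $\log\tan\alpha$.

We first vary the zeta function. Consider the operator $K=\kappa P_\B-\varphi I$. Along $\Y$ it multiplies $(\cos\alpha,\sin\alpha)$ by $\tan\alpha$, so it preserves $\E_\alpha^+$. It satisfies $Kd-dK=E$. Let $u$ be a coexact unit eigenform with eigenvalue $\nu>0$ and put $v=du/\sqrt\nu$. Using \eqref{Green} and the fact that $\varphi I$ is skew-adjoint, we obtain
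\[\re\langle Eu,du\rangle=\re\langle Kdu,du\rangle-\nu\re\langle Ku,u\rangle=\kappa\nu\bigl(\|P_\B v\|^2-\|P_\B u\|^2\bigr).\]
After conjugation by $U_\alpha$ the Laplacians have a fixed domain, and Duhamel's formula gives
\[\partial_\alpha\Tr e^{-t\Delta_{\alpha,q}}=-2t\sum e^{-t\nu}\re\langle Eu,du\rangle.\]
The sum is over an orthonormal basis of coexact eigenforms $u$ in degrees $q$ and $q-1$. A coexact form of degree $q$ thus enters $Z_\alpha$ with total coefficient $(-1)^q$. Hence
\[\partial_\alpha Z_\alpha(t)=-2\kappa\,t\,\partial_t\Str'(P_\B e^{-t\Delta_\alpha}).\]
By Lemma~\ref{TraceLemma}, the difference of two of the functions $Z_\alpha$ with $\alpha>0$ is $O(t^\infty)$ as $t\to0$. So the difference of the corresponding numbers $\zeta_\alpha'(0)$ is the integral of this difference against $dt/t$. We integrate the last display over compact intervals of $t$ and $\alpha$, and pass to the limit using part 2 of Lemma~\ref{TraceLemma}. The result is
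\[\partial_\alpha\zeta_\alpha'(0)=2\kappa\bigl(\chi(\B\setminus\Y)+\chi(\Y)\sin^2\alpha-\Str(P_\B\Pi_\alpha)\bigr).\]

Next we vary the $L^2$-metric. If $\omega$ is harmonic at the parameter $\alpha_0$, then the harmonic representative of $S_\alpha S_{\alpha_0}^{-1}\omega$ is $\Pi_\alpha S_\alpha S_{\alpha_0}^{-1}\omega$. Its derivative at $\alpha_0$ is $\dot\Pi\omega+\kappa\Pi P_\B\omega$, and $\dot\Pi\omega$ is orthogonal to the harmonic forms. Therefore $\log|S_\alpha\tau_{\pi/4}\sigma|^2_{L^2}$ has derivative $2\kappa\Str(P_\B\Pi_\alpha)$. Adding the two contributions gives
\[\partial_\alpha R_\alpha(S_\alpha\tau_{\pi/4}\sigma)=2\kappa\,\chi(\B\setminus\Y)+2\chi(\Y)\tan\alpha.\]

Finally, $S_\alpha$ acts on the sequences \eqref{Sequence} as multiplication by $\tan\alpha$ on the subcomplex and as the identity on the quotient. So $S_\alpha\tau_{\pi/4}=(\tan\alpha)^{\chi(\B\setminus\Y)}\tau_\alpha$. This factor accounts for the term $2\kappa\,\chi(\B\setminus\Y)$, and the lemma follows.
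\end{proof}

\begin{proof}[Proof of Lemma~\ref{ContinuityLemma}]
Choose $\mu>0$ below the first nonzero eigenvalue of $\Delta_0$. For small $\alpha$, the eigenforms of $\Delta_\alpha$ with eigenvalue less than $\mu$ span a complex $C_\alpha$ of constant dimension. The orthogonal projection $Q_\alpha$ onto it is continuous in $\alpha$. We compute $R_\alpha$ from $C_\alpha$ and the remaining eigenvalues.

The contribution of the remaining eigenvalues is continuous by dominated convergence. Indeed, their heat traces for $\alpha$ and for $0$ differ by $O(t)$ as $t\to0$, by Lemma~\ref{TraceLemma}, and they decay exponentially as $t\to\infty$. Both estimates are uniform in $\alpha$.

It remains to show that the $L^2$-norm of $\tau_\alpha\sigma$ in $\det C_\alpha$ is continuous. Write $C_0=H_\A\oplus H_\B$ for the harmonic forms on the two mirrors. Given $a\in H_\A$, choose a form $\tilde a$ on $\B$ with the same pullback to $\Y$. Then $d\tilde a$ is a closed element of $\Omega(\B,\Y)$. After changing $\tilde a$ by an element of $\Omega(\B,\Y)$ we may assume that $d\tilde a\in H_\B$, and we may take $\tilde a$ to be linear in $a$. Give $C_0$ the differential $(a,b)\mapsto(0,\tan\alpha\,d\tilde a)$. Then
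\[i_\alpha(a,b)=(a,\,b+\tan\alpha\,\tilde a)\]
is a chain map $C_0\to\E_\alpha^+$. It maps the sequence $0\to H_\B\to C_0\to H_\A\to0$ to \eqref{Sequence}, and is a quasi-isomorphism on the outer terms. So $\tau_\alpha$ is the map on determinant lines induced by $i_\alpha$.

The chain map $Q_\alpha i_\alpha\colon C_0\to C_\alpha$ is continuous in $\alpha$ and is the identity when $\alpha=0$. For small $\alpha$ it is therefore an isomorphism, and $\tau_\alpha\sigma=\det(Q_\alpha i_\alpha)\sigma$ in $\det C_\alpha$. The norm of this element is continuous.
\end{proof}

\section{The Comparison Theorem}\label{ComparisonSection}

We now compare the two metrics on an arbitrary cobordism. The quantity to be computed is defined in \S\ref{DefectDefinitions}. The main theorem is stated in \S\ref{DefectStatements}, together with three propositions that reduce it to a local calculation. These propositions are proved in \S\ref{DefectProofs}.

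\subsection{Definitions.}\label{DefectDefinitions}

A Euclidean vector bundle of rank $m$ with a metric connection has an Euler form $e$ of degree $m$. On the complement of the zero section it has an \emph{angular form} $\psi$ of degree $m-1$. Both take values in the orientation line, and both are natural under pullback. The form $\psi$ is invariant under positive rescaling and has the following properties \cite{MQ,BZ}.
\begin{itemize}
\item If the section $s$ is transverse to zero, then $s^*\psi$ is locally integrable and $d(s^*\psi)=e-\delta_s$, where $\delta_s$ is the current of integration over the zero set.
\item If $s$ is a parallel unit section, then $s^*\psi=-\frac12e(s^\perp)$, where $s$ comes first in the orientation.
\end{itemize}
In rank zero we have $e=1$ and $\psi=0$. We apply these constructions to $T\Lambda\W$ with its Levi-Civita connection. A gradient field $\xi$ is tangent to each fixed set $U^\gamma$, and so defines a vector field on $\Lambda\W$. Its zeros are the pairs $(p,\gamma)$ with $p$ critical. They are nondegenerate, with sign
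\begin{equation}\label{Sign}
\epsilon_\gamma(V_p)=(-1)^{\dim(V_p^-)^\gamma}=(-1)^{\ind p}\det(\gamma|V_p^-).
\end{equation}
On $U^\gamma$ the form $\theta$ is $\tr(\gamma\,h^{-1}dh)$, computed in a flat frame. It is closed, and it vanishes wherever $h$ is flat.

\begin{definition}[The defect]
A triple $(g,h,\xi)$ on a cobordism $\W$ is \emph{adapted} if, on the collars, $g=df^2+g_\Y$, the metric $h$ is pulled back from the boundary, and $\xi$ is a positive multiple of $\partial/\partial f$. The \emph{defect} is then the number
\[\D(\W)=R(\W)-M(\W)+\int_{\Lambda\W}\theta\wedge\xi^*\psi+\tfrac12\chi(\partial\W)\log2.\]
\end{definition}

\begin{definition}[Models]\label{ModelDefinition}
A \emph{type} is an orthogonal representation $V=V^-\oplus V^+$ of a finite group $G$, with the indicated splitting. We give it the function $f=-|x|^2+|y|^2$ and the gradient field $(-2x,2y)$, whose flow preserves $|x||y|$. Put
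\[H_{\varepsilon,\eta}(V)=\{(x,y):|f|\leq\varepsilon,\ |x||y|\leq\eta\}.\]
This compact manifold with corners has a bottom $T_-$ where $f=-\varepsilon$, a top $T_+$ where $f=\varepsilon$, and a side where $|x||y|=\eta$. The flow identifies the side with $\partial T_-\times[-\varepsilon,\varepsilon]$. The \emph{model} $W(V)$ is obtained by gluing $T_-\times[-1,1]$ to $H_{1,1}(V)$ along the side. It is a $G$-manifold and a cobordism, with a single critical point, of type $V$. For a representation $F$ of $G$ we write
\[c(G,V,F)=\D\bigl([W(V)/G]\bigr),\]
the coefficients being the flat bundle given by $F$.
\end{definition}

\subsection{Statements.}\label{DefectStatements}

The theorem in the introduction is the case $\partial\W=\emptyset$ of the following result.

\begin{theorem}[Comparison]\label{MainTheorem}
For every cobordism $\W$, every flat bundle and every adapted triple,
\[\D(\W)=\frac14\sum_p\frac1{|G_p|}\sum_{\gamma\in G_p}\epsilon_\gamma(V_p)\tr(\gamma|F_p)\bigl(J(\gamma,V_p^+)-J(\gamma,V_p^-)\bigr).\]
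\end{theorem}

\begin{proposition}[Invariance]\label{InvarianceProposition}
The defect does not depend on the adapted triple. In particular it does not depend on the metrics chosen along the boundary.
\end{proposition}

\begin{proposition}[Additivity]\label{AdditivityProposition}
If a regular level of $f$ divides $\W$ into $\W_1$ and $\W_2$, then $\D(\W)=\D(\W_1)+\D(\W_2)$. If $f$ has no critical points then $\D(\W)=0$.
\end{proposition}

\begin{proposition}[Localization]\label{LocalizationProposition}
$\D(\W)=\sum_pc(G_p,V_p,F_p)$.
\end{proposition}

Theorem~\ref{MainTheorem} follows from Proposition~\ref{LocalizationProposition} together with the value of $c$, which is found in Proposition~\ref{ConstantProposition}.

\subsection{Proofs.}\label{DefectProofs}

\begin{proof}[Proof of Proposition~\ref{InvarianceProposition}]
Any two adapted triples are joined by a path $(g_u,h_u,\xi_u)$ of adapted triples: we interpolate $g$, $h$, and the auxiliary metric that defines $\xi$. Such a path gives forms $\theta$, $e$ and $\xi^*\psi$ on $[0,1]\times\Lambda\W$, as described in Appendix~\ref{AnomalyAppendix}. Write $\mathcal I(\W)$ for the integral of $\theta\wedge e$ over this space, and define $\mathcal I(\Y_\pm)$ in the same way using the Euler forms of $\Lambda\Y_\pm$.

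Apply the anomaly formula, Theorem~\ref{AnomalyTheorem}, to the mirror of $\W$. In a chart with group $G\times\Z_2$, the elements of $G$ contribute the integral over $\Lambda\W$. The other elements contribute a copy of $\Lambda\Y_\pm$ with weight $\frac12$, on which the reflection acts on $F$ as $\pm1$. Thus
\begin{equation}\label{ChangeR}
R_1-R_0=\mathcal I(\W)+\tfrac12\mathcal I(\Y_+)-\tfrac12\mathcal I(\Y_-).
\end{equation}

On the other hand $d(\theta\wedge\xi^*\psi)=-\theta\wedge e+\theta\wedge\delta_\xi$. Along $[0,1]\times\Lambda\Y_\pm$ the field $\xi$ is a positive multiple of a parallel unit section, so $\xi^*\psi$ is $-\frac12$ times the Euler form of $\Lambda\Y_\pm$. The face $[0,1]\times\Lambda\Y_\pm$ occurs in the boundary with sign $\mp$. Stokes' theorem therefore gives
\begin{equation}\label{ChangeIntegral}
\Bigl[\int_{\Lambda\W}\theta\wedge\xi^*\psi\Bigr]_{u=0}^{u=1}+\tfrac12\mathcal I(\Y_+)-\tfrac12\mathcal I(\Y_-)=-\mathcal I(\W)+\int\theta\wedge\delta_\xi.
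\end{equation}
By \eqref{Sign}, the last integral is
\[\sum_p(-1)^{\ind p}\int_0^1\frac1{|G_p|}\sum_{\gamma\in G_p}\det(\gamma|V_p^-)\tr(\gamma\,h^{-1}\partial_uh)\,du.\]
The integrand is the trace of $h^{-1}\partial_uh$ on $(F_p\otimes o_p)^{G_p}$, so this expression equals $M_1-M_0$. Combining \eqref{ChangeR} and \eqref{ChangeIntegral} shows that $\D$ takes the same value at both ends of the path.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{AdditivityProposition}]
Let $\Y$ be the level. Use the flow of $\xi$ to give it a collar, and choose metrics that are products there. The Milnor metric is additive because \eqref{Fusion} is associative, and the integral is plainly additive. Theorem~\ref{GluingTheorem}, applied to the mirror of $\W$, gives $R(\W)=R(\W_1)+R(\W_2)+\chi(\Y)\log2$. The last term is exactly the amount by which the boundary terms of $\D(\W_1)$ and $\D(\W_2)$ exceed that of $\D(\W)$.

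If there are no critical points then $\W=\Y\times[a,b]$, and we take product metrics. The cohomology vanishes and $M=0$. Lemma~\ref{ElementaryLemma} gives $R=-\chi(\Y)\log2$, which cancels the boundary term. The form $\theta\wedge\xi^*\psi$ is pulled back from $\Lambda\Y$ and has degree $\dim\Lambda\Y+1$ on each component, so it is zero.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{LocalizationProposition}]
Choose $\xi$ to be $(-2x,2y)$ in a Morse chart around each critical point. By Proposition~\ref{AdditivityProposition} we may assume that $0$ is the only critical value and that $\W=f^{-1}[-\varepsilon,\varepsilon]$, with $\varepsilon$ as small as we please. For $\varepsilon$ and $\eta$ small, the Morse charts contain disjoint copies of the stacks $[H_{\varepsilon,\eta}(V_p)/G_p]$. Let $\A$ be their union and let $\mathfrak T_\pm=\A\cap\Y_\pm$. Let $\B$ be the closure of the complement of $\A$. Every flow line in $\B$ runs from $\Y_-$ to $\Y_+$, so that
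\[\B=\Y_0\times[-\varepsilon,\varepsilon],\qquad\A\cap\B=\partial\Y_0\times[-\varepsilon,\varepsilon],\]
where $\Y_0$ is the closure of $\Y_-\setminus\mathfrak T_-$.

We are free to choose the metrics. On $H_{\varepsilon,\eta}(V_p)$ take an invariant Riemannian metric, depending only on $G_p$, $V_p$, $\varepsilon$ and $\eta$, that is a product near the top and the bottom. Near the side we require it to be the product of a metric on $\partial T_-$, a normal interval and $df^2$. Take $h$ on $\A$ to be the flat metric given by an invariant inner product on each $F_p$. Extend $g$ and $h$ over $\B$ as products of metrics on $\Y_0$ with the interval, keeping them products near $\partial\Y_0$. Then $\theta\wedge\xi^*\psi$ vanishes on $\Lambda\A$ because $h$ is flat, and on $\Lambda\B$ because it is pulled back from $\Lambda\Y_0$.

Pass to the mirror of $\W$. There $\A\cap\B$ becomes a \emph{closed} hypersurface with a product collar, and Theorem~\ref{GluingTheorem} applies to it. The hypersurface is the product of $\partial\Y_0$ with an interval having one relative and one absolute end, so its Euler characteristic is zero. Similarly $\B$ becomes the product of the same interval with $\Y_0$, the boundary of $\Y_0$ being relative. It has no cohomology, and Lemma~\ref{ElementaryLemma} gives
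\[R(\W)=R(\A)-\chi(\Y_0\setminus\partial\Y_0)\log2.\]
Here $R(\A)$ is formed with the bottom relative and with the top and side absolute. The identification of $\lambda(\W\setminus\Y_-)$ with $\lambda(\A\setminus\mathfrak T_-)$ is given by restriction. Since the negative discs lie in $\A$, it carries $M(\W)$ to the metric $M(\A)$ that those discs define. Finally
\[\chi(\Y_\pm)=\chi(\mathfrak T_\pm)+\chi(\Y_0\setminus\partial\Y_0).\]
The terms involving $\Y_0$ cancel from the defect, leaving
\[\D(\W)=R(\A)-M(\A)+\tfrac12\bigl(\chi(\mathfrak T_-)+\chi(\mathfrak T_+)\bigr)\log2.\]
The right-hand side is a sum over $p$, and the term for $p$ depends only on $(G_p,V_p,F_p)$ and the choices made on $H_{\varepsilon,\eta}(V_p)$. Running the same argument, with the same choices, on the cobordism $[W(V_p)/G_p]$ shows that this term is $c(G_p,V_p,F_p)$.
\end{proof}

\section{Global quotients}\label{QuotientsSection}

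The numbers $c(G,V,F)$ belong to global quotients by finite groups, where character theory is available. In this section we compute them, and so complete the proof of Theorem~\ref{MainTheorem}. All metrics on $F$ will be flat, so that $\theta=0$.

\begin{proposition}\label{ConstantProposition}
For every type $V$ and every representation $F$,
\[c(G,V,F)=\frac1{4|G|}\sum_{\gamma\in G}\epsilon_\gamma(V)\tr(\gamma|F)\bigl(J(\gamma,V^+)-J(\gamma,V^-)\bigr).\]
\end{proposition}

Let $W$ be a $G$-manifold that is a cobordism for an invariant Morse function. The defect of $[W/G]$ is additive in the representation $F$. So there is a unique class function $\D_\gamma(W)$ for which
\[\D([W/G])=\frac1{|G|}\sum_{\gamma\in G}\D_\gamma(W)\tr(\gamma|F)\]
for all $F$. We set $b_\gamma(V)=\epsilon_\gamma(V)\D_\gamma(W(V))$. The proposition says that
\begin{equation}\label{Target}
b_\gamma(V)=\tfrac14\bigl(J(\gamma,V^+)-J(\gamma,V^-)\bigr).
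\end{equation}

\begin{lemma}\label{ClassLemma}
The number $\D_\gamma(W)$ is unchanged if $G$ is replaced by a subgroup containing $\gamma$. It equals $\sum\epsilon_\gamma(V_p)b_\gamma(V_p)$, summed over the critical points $p\in W$ fixed by $\gamma$.
\end{lemma}
\begin{proof}
Give $\bigoplus_{p\in W}o_p$ the metric in which orientations are orthonormal. The $L^2$-metric and the Milnor metric of $[W/G]$ are obtained from $\Omega(W)\otimes F$ and $\bigoplus_po_p\otimes F$ by taking $G$-invariants and dividing squared norms by $|G|$. Multiplying all of these norms by one constant changes $R$ and $M$ by the same multiple of the Euler characteristic, and so leaves the defect unchanged. Frobenius reciprocity now shows that the defect for a subgroup with coefficients $F$ equals the defect for $G$ with coefficients in the induced representation. This is the first claim. By Proposition~\ref{LocalizationProposition}, $\D_\gamma(W)$ is the sum, over the critical orbits, of the class functions induced from $\D_\gamma(W(V_p))$ on $G_p$. This is the second claim.
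\end{proof}

\begin{lemma}\label{ProductLemma}
Let $L$ be a closed $G$-manifold with an invariant Morse function $f_L$. Then for every type $V$,
\[\sum_q\epsilon_\gamma(V_q)\bigl(b_\gamma(V\oplus V_q)-b_\gamma(V)\bigr)=\D_\gamma(L),\]
where $q$ runs over the critical points of $f_L$ fixed by $\gamma$.
\end{lemma}
\begin{proof}
Write $W=W(V)$, with function $f\colon W\to[-1,1]$ and bottom $Y_-$. Let $\rho$ be a function on $[-1,1]$ equal to $1$ near $0$ and to $0$ near $\pm1$. For small $s>0$, the function
\[f_s=f+s\rho(f)f_L\]
makes $W\times L$ into a cobordism. Its critical points are the points $(0,q)$ with $q$ critical for $f_L$, and their types are $V\oplus V_q$. We let $G\times G$ act and take coefficients $F\otimes F'$. Write $\chi$ for the Euler characteristic of $[(W\setminus Y_-)/G]$ with coefficients $F$, and $\chi'$ for that of $[L/G]$ with coefficients $F'$.

We claim that under the K\"unneth isomorphism the Milnor metric of $f_s$ is $\chi'M([W/G])+\chi M([L/G])$. For a regular value $t$ of $f_L$, compare
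\[\{f_s\leq st\}\setminus(Y_-\times L)\qquad\text{with its closed subset}\qquad f^{-1}(-1,0]\times\{f_L\leq t\}.\]
The difference of these sets maps to $L$. Each fibre is either $f^{-1}(-1,u]$ with $u<0$, or $f^{-1}(0,u]$ with $u\geq0$. So it is empty or the product of a level set with a half-open interval. Restriction is therefore an equivariant isomorphism on compactly supported cohomology, compatible with change of $t$. The filtration given by $f_s$ is thus the tensor product of $H_c^*(W\setminus Y_-)$ with the filtration given by $f_L$. The negative disc at $(0,q)$ is the product of the negative discs at $0$ and $q$, and the orders of the isotropy groups multiply. The claim follows.

The Ray--Singer metric obeys the same product rule, by Lemma~\ref{ElementaryLemma}, and the boundary term is multiplied by $\chi'$. Hence the defect of the product is $\chi'\D([W/G])+\chi\D([L/G])$. By \eqref{Sign} and Lemma~\ref{MorseLemma}, the class functions corresponding to $\chi$ and $\chi'$ are $\epsilon_\gamma(V)$ and $\sum_q\epsilon_\gamma(V_q)$. So
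\[\D_{(\gamma,\gamma)}(W\times L)=\sum_q\epsilon_\gamma(V_q)\,\epsilon_\gamma(V)b_\gamma(V)+\epsilon_\gamma(V)\D_\gamma(L).\]
Restrict to the diagonal subgroup and evaluate the left-hand side by Lemma~\ref{ClassLemma}. Dividing by $\epsilon_\gamma(V)$ gives the result.
\end{proof}

\begin{lemma}\label{SphereLemma}
Let $G$ be generated by $\gamma$, acting on $S^2\subset\C\times\R$ by the rotation $w\mapsto e^{2\pi ia}w$. Suppose that $0<a<1$ and that $a$ has denominator $m$. Take the function $\pm(|w|^2+s\re w^m)$ with $s>0$ small. Then $\D_\gamma(S^2)=\pm j(a)$.
\end{lemma}
\begin{proof}
Take the upper sign first. The function has minima at the two poles, and $m$ saddles and $m$ maxima on the equator. Its Milnor metric is that of the cochain complex of the cell structure with $2$ vertices, $m$ meridians and $m$ lunes. As in the proof of Lemma~\ref{ClassLemma}, we may omit the factor $1/|G|$ from all squared norms. Only the characters of $G$ that factor through the rotation group $\Z_m$ contribute, and we index them by $k=0,\dots,m-1$. For each of them $\zeta=0$ by Lemma~\ref{ElementaryLemma}.

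If $k\neq0$ then there is no cohomology and $R=0$. The cochain complex has one generator in each of the degrees $1$ and $2$, and its differential has norm $|1-e^{2\pi ik/m}|$. The defect is therefore $-2\log|1-e^{2\pi ik/m}|$.

If $k=0$ we evaluate on the constant function $1$ and the $2$-form of total integral $1$. Their $L^2$-norms have product $1$, so $R=0$. The invariant $0$-cochains have the basis $(1,1),(1,0)$, of volume $1$. The coboundary of $(1,0)$ has norm $\sqrt m$, and the invariant $2$-cochain of total integral $1$ has norm $1/\sqrt m$. The Milnor norm is thus $1/m$, and the defect is $2\log m$.

Summing over the characters gives
\[\D_\gamma(S^2)=2\log m-2\sum_{k=1}^{m-1}\cos(2\pi ka)\log|1-e^{2\pi ik/m}|.\]
By Gauss's formula for $\Gamma'/\Gamma$ at rational numbers, the right-hand side is $j(a)$. With the lower sign the cochain complex is replaced by its transpose. Each Milnor norm above is then inverted, and the defect changes sign.
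\end{proof}

\begin{proof}[Proof of Proposition~\ref{ConstantProposition}]
By Lemma~\ref{ClassLemma} we may assume that $\gamma$ generates $G$. Then $V^-$ and $V^+$ are sums of trivial lines, sign lines and rotation planes. If $P$ is a representation, we write $V\oplus P^\pm$ for the type obtained by adding $P$ to $V^\pm$. We prove \eqref{Target} by adding one summand at a time.

For $V=0$ the model is a point and $b_\gamma(0)=0$. For $V=\R^+$ the model is an interval with two absolute ends. Here $R=-\log2$, $M=0$ and $\chi(\partial W)=2$, so that $b_\gamma(\R^+)=0$.

Next let $L$ be $S^1$ or $S^2$, with the trivial action and the height function. Both $R$ and $M$ vanish on the integral generator, so $\D_\gamma(L)=0$. For $S^1$, Lemma~\ref{ProductLemma} gives $b_\gamma(V\oplus\R^+)=b_\gamma(V\oplus\R^-)$. For $S^2$ it then gives $b_\gamma(V\oplus\R^+\oplus\R^+)=b_\gamma(V)$. Hence $b_\gamma(V)=0$ whenever $G$ acts trivially on $V$.

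Now let $P$ be a plane that $\gamma$ rotates through $2\pi a$, with $0<a<1$. In Lemma~\ref{SphereLemma} the only critical points fixed by $\gamma$ are the two poles, and both have type $P^\pm$. So Lemma~\ref{ProductLemma} gives
\[b_\gamma(V\oplus P^\pm)-b_\gamma(V)=\pm\tfrac12j(a)=\pm\tfrac14J(\gamma,P).\]

Finally let $P$ be a sign line. Take $L$ to be the unit circle in $P\oplus\R$, with the function $\pm x^2$, where $x$ is the coordinate on $P$. Again there are two fixed critical points, both of type $P^\pm$. So $b_\gamma(V\oplus P^\pm)-b_\gamma(V)$ does not depend on $V$. Since $P\oplus P$ is a rotation plane with $a=\frac12$, this difference must be $\pm\frac14J(\gamma,P)$. This proves \eqref{Target}.
\end{proof}

\section{Stable Morse functions}\label{StableSection}

We now specialize Theorem~\ref{MainTheorem} to stable Morse functions on a closed orbifold. Mayer \cite{Mayer} proved that every closed manifold with an action of a compact Lie group has an invariant Morse function whose isotropy groups act trivially on the negative normal spaces of the critical orbits. Applied to the frame bundle of the effective quotient of $\X$, this shows that $\X$ has a stable Morse function. The word \emph{stable} is taken from \cite{BL}.

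\begin{corollary}\label{RaySingerCorollary}
Suppose that $h$ is flat, or more generally that $\theta=0$. If $f$ is stable then
\[\log\frac{\|\cdot\|_\RS^2}{\|\cdot\|_f^2}=\frac14\int_{\Lambda\X}\tr(\gamma|F)\,J(\gamma,T\X)\,e(T\Lambda\X).\]
In particular $\|\cdot\|_f$ is the same for all stable $f$. If $\X$ is oriented and of odd dimension, then $\|\cdot\|_\RS=\|\cdot\|_f$.
\end{corollary}
\begin{proof}
Stability gives $J(\gamma,V_p^-)=0$ and $J(\gamma,V_p^+)=J(\gamma,T_p\X)$. The function $\tr(\gamma|F)J(\gamma,T\X)$ is locally constant on $\Lambda\X$, and the sum in Theorem~\ref{MainTheorem} is one quarter of its integral against $\delta_\xi$. This equals the stated integral because $e-\delta_\xi$ is exact. An element of $SO(2k+1)$ has a fixed space of odd dimension. So in the last case every component of $\Lambda\X$ has odd dimension, and $e=0$.
\end{proof}

\begin{corollary}
Let $\X$ be a closed, connected, oriented, effective orbifold of odd dimension $n$, and suppose that $\bar\X$ has the rational cohomology of $S^n$. Let $\bar\X_k$ be the set of points whose isotropy group has order $k$, and let $\chi_c$ denote the ordinary compactly supported Euler characteristic. Then for every Riemannian metric
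\[\mathrm{Vol}(\X)\prod_q(\det{}'\Delta_q)^{(-1)^qq/2}=\prod_q\bigl|H^q(\bar\X;\Z)_{\mathrm{tors}}\bigr|^{(-1)^q}\prod_kk^{-\chi_c(\bar\X_k)/2}.\]
\end{corollary}
\begin{proof}
Take $F=\C$ and a stable $f$. We evaluate both metrics on the element of $\lambda(\X)$ given by integral generators of $H^0$ and $H^n$ modulo torsion. Its Ray--Singer norm is the left-hand side.

Since $G_p$ acts trivially on $V_p^-$, the proof of Lemma~\ref{MorseLemma} works over $\Z$, and each critical point contributes one copy of $\Z$. So the integral cochains of $\bar\X$ are equivalent, as a filtered complex, to a free complex with one generator for each critical point. That generator has norm $|G_p|^{-1/2}$. The Milnor norm of our element is therefore
\[\prod_q\bigl|H^q(\bar\X;\Z)_{\mathrm{tors}}\bigr|^{(-1)^q}\prod_p|G_p|^{-(-1)^{\ind p}/2}.\]
The flow preserves $\bar\X_k$, and the negative disc of $p$ lies entirely in $\bar\X_{|G_p|}$. The same proof applied to $\bar\X_k$ thus gives $\chi_c(\bar\X_k)=\sum_{p\in\bar\X_k}(-1)^{\ind p}$. Now apply Corollary~\ref{RaySingerCorollary}.
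\end{proof}

\begin{example}[The teardrop]
Let $\X$ be the sphere with a single cone point of order $m>1$. It is not covered by a manifold. Take $F=\C$, and let $f$ have its minimum at the cone point and one other critical point. On the integral generator we have $R=0$ and $M=-\log m$. The right-hand side of the theorem in the introduction is
\[\frac1{4m}\sum_{k=1}^{m-1}2j(k/m)=\frac1m\sum_{k=1}^{m-1}\Bigl(\Gamma'(1)-\frac{\Gamma'}{\Gamma}\Bigl(\frac km\Bigr)\Bigr),\]
which equals $\log m$ by the multiplication formula for $\Gamma$. The two sides agree.
\end{example}

\appendix

\section{Heat kernels}

The following facts are standard. They are obtained chart by chart from Donnelly's expansion for isometries \cite{Donnelly}; see \cite{Ma,SY}.

\begin{proposition}\label{HeatProposition}
Let $\X$ be a closed Riemannian orbifold with a Hermitian flat bundle. Then $d+d^*$ is essentially self-adjoint and has compact resolvent. Its eigenforms are smooth, and its eigenvalue counting function is bounded by a polynomial. As $t\to0$, each $\Tr e^{-t\Delta_q}$ has an asymptotic expansion in integer powers of $t^{1/2}$.
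\end{proposition}

The wave operators $e^{is(d+d^*)}$ propagate supports with speed at most one. The usual energy estimate also proves this for the operators on $\E_\alpha$ in \S\ref{FamilySubsection}, with supports measured by the coordinate $r$, because multiplication by a function of $r$ preserves their domains. The next lemma is the standard consequence \cite{CGT}.

\begin{lemma}\label{LocalityLemma}
Let $D$ and $D'$ be two such operators, identified over the $\rho$-neighbourhood of a set $S$. Let $Q$ be multiplication by the characteristic function of $S$, followed by an orthogonal projection of the fibres. Then
\[\Tr(Qe^{-tD^2})-\Tr(Qe^{-tD'^2})=O(t^\infty).\]
The constants depend only on $\rho$ and on polynomial bounds for the two counting functions.
\end{lemma}
\begin{proof}
By cutting off the Fourier transform, write $e^{-tx^2}=k_t(x)+k_t'(x)$, where the transform of $k_t$ is supported in $(-\rho,\rho)$ and $k_t'$ is $O(t^\infty)$ in every Schwartz seminorm. Finite propagation gives $Qk_t(D)Q=Qk_t(D')Q$. The trace norms of $k_t'(D)$ and $k_t'(D')$ are $O(t^\infty)$ by the counting bounds.
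\end{proof}

\section{The anomaly formula}\label{AnomalyAppendix}

Let $(g_u,h_u)$, for $0\leq u\leq1$, be a path of metrics on an orbifold $\X$ and a flat bundle $F$. Pull $F$ back to $[0,1]\times\X$ and give it the metric $h_u$ over the slice $u$. This defines a closed form $\theta=\tr(\gamma\,h^{-1}dh)$ on $[0,1]\times\Lambda\X$, which now has a $du$-component. Give the pullback of $T\Lambda\X$ the metric connection that is Levi-Civita on each slice and is $\partial_u+\frac12g^{-1}\partial_ug$ in the direction of $u$. Let $e$ and $\psi$ be its Euler and angular forms. In orientations, $du$ comes first.

\begin{theorem}[Ma \cite{Ma}; see also \cite{BZeq,SY}]\label{AnomalyTheorem}
If $\X$ is closed, then
\[R_1(\X)-R_0(\X)=\int_{[0,1]\times\Lambda\X}\theta\wedge e.\]
\end{theorem}

In the references the integration over $u$ is carried out, which leaves one term for the change in $h$ and one containing the Chern--Simons transgression of $e$.

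The effective case implies the general one. If $K$ is the ineffective isotropy group, then the forms on $\X$ with values in $F$ are the forms on the effective quotient with values in $F^K$. The two $L^2$-norms differ by a constant, which does not affect $R_1-R_0$. Averaging $\tr(\gamma\,h^{-1}dh)$ over a coset of $K$ gives the corresponding trace on $F^K$.

Flows and Morse functions are available on compact proper stacks whose isotropy groups have positive dimension, but we know of no counterpart there to the results in these appendices.

\begin{question}
Is there a Ray--Singer metric for an arbitrary compact proper differentiable stack, and can it be computed from a Morse function?
\end{question}

\end{document}
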